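\documentclass[reqno,12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HH}{\mathbb H}
\newcommand{\M}{\mathcal M}
\newcommand{\OO}{\mathcal O}
\newcommand{\PSL}{\mathrm{PSL}(2,\R)}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Capa}{Cap}

\title[Ergodicity of the isomonodromy foliation]{Ergodicity of the Isomonodromy Foliation of Hyperbolic Surfaces With One Branch Point}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that, in every genus $g\ge2$, the isomonodromy foliation of the moduli space of closed hyperbolic surfaces with one cone point of angle $4\pi$ is ergodic. In particular, almost every such surface can be deformed, without changing its holonomy, to approximate any other. The main step is to show that, if the holonomy is faithful and no simple closed curve is parabolic, then the surface can be pinched by moving its branch point a finite distance.
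\end{abstract}

\maketitle

\section{Introduction}

A branched geometric structure on a surface is not determined by its holonomy, since the branch points can be moved. These motions foliate the moduli space of structures. For translation surfaces the result is the isoperiodic foliation, whose dynamics is well understood. Its ergodicity on the principal stratum was proven by McMullen in genus two and three \cite{mc}, and by Calsamiglia--Deroin--Francaviglia \cite{cdf2} and Hamenst\"adt \cite{ham} in general.

For branched hyperbolic surfaces, work has concentrated on the holonomies. Goldman conjectured that the mapping class group acts ergodically on the non-Fuchsian components of the $\PSL$ character variety \cite{g06}. March\'e and Wolff settled the question in genus two \cite{mw}. Recently Lin treated Euler number zero \cite{lin}, and Wan treated small non-zero Euler number \cite{wan}. At the other extreme, Deroin and Tholozan proved that every representation of Euler number $3-2g$ is the holonomy of a hyperbolic metric with exactly one cone point, of angle $4\pi$ \cite{dt}.

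In this paper we study the foliation itself in this last case. Let $\M$ be the moduli space of closed oriented hyperbolic surfaces of genus $g\ge2$ with one cone point of angle $4\pi$. By \cite{mco}, \cite{tro}, it is the moduli space $\M_{g,1}$ of pointed Riemann surfaces. The deformations with constant holonomy are the leaves of a two-dimensional foliation of $\M$, the \emph{isomonodromy foliation}. First, we have

\begin{thm}\label{thm1}
For every $g\ge2$ the isomonodromy foliation of $\M$ is ergodic with respect to the Lebesgue measure class. In particular, almost every leaf is dense.
\end{thm}

To our knowledge this was not known in any genus. Together with \cite{dt}, it implies Goldman's conjecture for Euler number $\pm(2g-3)$, because an invariant set of characters pulls back under the holonomy submersion to a union of leaves. The reverse implication would require control of the components of the fibers of the holonomy map, and we use no such information. Second, we have

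\begin{thm}\label{thm2}
Suppose that the holonomy of $Y\in\M$ is faithful and sends no simple closed curve to a parabolic. Then moving the branch point of $Y$ along a suitable path of finite length pinches a simple closed curve with elliptic holonomy.
\end{thm}

Near a pinched curve, a leaf winds around a two-dimensional torus with a slope that is almost surely irrational. Thus a function which is constant on leaves is invariant under a twist flow. We produce enough pinchable curves for these flows to span the directions transverse to the foliation. Deriving ergodicity from twist flows is due to Goldman, see \cite{gx}, and was carried out for elliptic curves in \cite{mw}. Degeneration to nodal surfaces is also central in \cite{cdf2} and \cite{ham}.

Most of the paper is devoted to Theorem \ref{thm2}. If it fails, the leaf is a complete hyperbolic plane. A Riccati inequality then shows that all lengths vary slowly along the leaf, and we use this to describe the ways in which its surfaces can degenerate (section \ref{sec:complete}). The outcome is a compact family of bordered surfaces on which the energy of a certain harmonic function must have an interior minimum. This is impossible, because the derivative of the energy is a residue of the Hopf differential, and this residue is a \emph{square} (section \ref{sec:cap}). The last point is a linear version of Osserman's observation that least area surfaces in $\R^3$ have no true interior branch points \cite{os}.

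We do not treat surfaces with more than one branch point.

\section{Setup and an example}

Let $S$ be a closed oriented surface of genus $g$, let $b\in S$, and set $\pi_1=\pi_1(S,b)$. A marked surface $Y$ with cone point $b$ has a holonomy $\rho:\pi_1\to\PSL$, and the base lift $\tilde b$ of $b$ develops to a point $y\in\HH$. The pair $(\rho,y)$ determines the triangles of any geodesic triangulation with vertex $b$. Therefore $(\rho,y)$, up to conjugation, is a local coordinate on the space of marked surfaces. A \emph{leaf} is a connected component of a set $\{\rho=\text{const}\}$, and we give it the hyperbolic metric pulled back by $y$. If the leaf is complete, then $y$ identifies it with $\HH$.

Two geodesic segments of equal length that leave $b$ at angle $2\pi$ are called \emph{twins}. They develop to the same segment $[y,y']$. If they are embedded and disjoint away from $b$, then slitting along them and regluing crosswise moves $Y$ along its leaf from $y$ to $y'$; see \cite{tan}, \cite{cdf1}.

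\subsection{Example: opening a node}\label{sec:example}
Let $N$ be a closed hyperbolic surface with cone points $p_1,p_2$ of angles $\theta$ and $2\pi-\theta$. We allow $N$ to be connected of genus $g-1$, or to have two components $N_i\ni p_i$ of total genus $g$. Choose directions
\[
(u_1,u_2)\in \R/\theta\Z\times\R/(2\pi-\theta)\Z
\]
at the cone points, slit along embedded disjoint segments of length $r$ in these directions, and reglue crosswise. The $p_i$ merge into a smooth point $x$, and the tips of the slits merge into a point $b$ of angle $4\pi$. We obtain a surface $Y(N,u_1,u_2,r)\in\M$.

The slits have become twins that end at the same point $x$ and form a simple closed curve $\alpha$. We call such a pair of twins a \emph{node}. Every node arises in this way, as one sees by cutting along it and zipping up both sides. The holonomy of $\alpha$ is a rotation of angle $\theta$, and letting $r\to0$ pinches $\alpha$. Nodes persist under perturbation, since one can take the twins that develop towards the new fixed point of $\rho(\alpha)$. Thus $(N,u_1,u_2,r)$ are local coordinates on $\M$.

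Changing $r$, or rotating $u_1$ and $u_2$ by the same angle, only moves $y$. Hence $N$ and $t=u_1-u_2$ are local coordinates on the character variety, and translation in $t$ is the twist flow along $\alpha$. We use Goldman's theorem \cite{g86} that the twist flows along a simple closed curve are the Hamiltonian flows of functions of its trace. In particular, translation in $t$ is symplectic.

If $\theta/2\pi$ is irrational, then simultaneous rotation is minimal and ergodic on the torus of pairs $(u_1,u_2)$. By Fubini's theorem, a bounded measurable function $F$ on $\M$ that is constant on leaves satisfies
\begin{equation}\label{eq:f}
F\big(Y(N,u_1,u_2,r)\big)=f(N)\quad\text{almost everywhere}
\end{equation}
for some measurable function $f$.

\subsection{Loops}\label{sec:loops}
The universal cover of $Y$ is $\mathrm{CAT}(-1)$. For $\gamma\in\pi_1$ let $|\gamma|$ be the distance in it from $\tilde b$ to $\gamma\tilde b$, and let $d_\gamma(y)=d(y,\rho(\gamma)y)$. We call $\gamma\neq1$ a \emph{loop} if the geodesic from $\tilde b$ to $\gamma\tilde b$ meets no other cone point. This is an open condition, and it implies $|\gamma|=d_\gamma(y)$. In general this geodesic is a concatenation of loops, so $|\gamma|$ is $2$-Lipschitz along leaves. If the two ends of a loop make an angle $\varphi$ at $b$, then
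\begin{equation}\label{eq:grad}
|\nabla d_\gamma|=2|\cos(\varphi/2)|.
\end{equation}
Recall also that
\begin{equation}\label{eq:disp}
\sinh(d_\gamma/2)=C\sinh r,\qquad Ce^{r},\qquad\text{or}\qquad C\cosh r
\end{equation}
when $\rho(\gamma)$ is elliptic, parabolic or hyperbolic. Here $r$ is the distance to the fixed point, a Busemann function, or the distance to the axis, respectively.

A \emph{minimal pair} $(\beta,\gamma)$ consists of a shortest non-trivial element $\beta$ and a shortest element $\gamma\notin\langle\beta\rangle$. Their lengths
\[
s=|\beta|,\qquad c=|\gamma|
\]
are continuous functions of $Y$. By the usual exchange argument, $\beta$ and $\gamma$ are simple loops that meet only at $b$. The branch point can always be moved in any direction by any distance less than $s/2$.

\subsection{Proofs of the theorems}
Call $\rho$ \emph{generic} if
\begin{enumerate}
\item[(G1)] it is faithful;
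\item[(G2)] no simple closed curve is parabolic;
\item[(G3)] disjoint, non-isotopic, hyperbolic simple closed curves have incommensurable translation lengths.
\end{enumerate}
Faithful representations are dense in $\mathrm{Hom}(\pi_1,\PSL)$ by \cite{dk}, so by analyticity (G1) holds almost everywhere on $\M$. At a faithful representation, the twist fields along disjoint non-isotopic curves are linearly independent, because the complementary pieces have trivial centralizers. The differentials of the traces of these curves are therefore independent as well. Thus (G2) and (G3) also hold almost everywhere.

Let $\OO\subset\M$ be the union of the leaves that contain a surface with a non-separating node. It is open. In the remainder of the paper we prove the following four propositions.

\begin{proposition}\label{prop:erg}
A bounded measurable function that is constant on leaves is almost everywhere constant on $\OO$.
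\end{proposition}

\begin{proposition}\label{prop:incomplete}
An incomplete leaf satisfying \textup{(G1)} contains a surface with a node.
\end{proposition}

\begin{proposition}\label{prop:complete}
No leaf satisfying \textup{(G1)} and \textup{(G2)} is complete.
\end{proposition}

\begin{proposition}\label{prop:sep}
A leaf with generic holonomy that contains a surface with a separating node lies in $\OO$.
\end{proposition}

\begin{proof}[Proofs of Theorems \ref{thm1} and \ref{thm2}]
Theorem \ref{thm2} follows from Propositions \ref{prop:incomplete} and \ref{prop:complete}. Together with Proposition \ref{prop:sep}, they show that $\OO$ has full measure. Theorem \ref{thm1} now follows from Proposition \ref{prop:erg}.
\end{proof}

\section{Ergodicity via twisting}

\begin{proof}[Proof of Proposition \ref{prop:erg}]
It suffices to show that the function $f$ in \eqref{eq:f} is almost everywhere constant on the space of connected surfaces $N$.

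Let $a$ be a simple geodesic arc in $N$ from $p_1$ to $p_2$, of length $\ell_a$. When the node is opened, $a$ closes up to a simple curve $\gamma_a$ that crosses $\alpha$ once. Its holonomy carries the frame $(p_1,u_1)$ to the frame $(p_2,u_2)$, developed along $a$. Hence, up to sign,
\begin{equation}\label{eq:trace}
\tr\rho(\gamma_a)=2\cosh(\ell_a/2)\cos\big((t-t_a)/2\big),
\end{equation}
where $t_a$ is a smooth local function of $N$.

Let $t_0$ be a value of $t$ for which both $u_i$ can be taken to point along $a$. For nearby $(N,t)$, a simultaneous rotation makes the two slits aim at a common point of the perpendicular bisector of $a$. Lengthen the slits until they almost meet. The remaining segments then form a non-separating node in the class $\gamma_a$. Its angles tend to $\pi$ as the slits approach $a$. Apply \eqref{eq:f} to this second node. We find that $f(N)$, regarded as a function of $(N,t)$, is annihilated as a distribution by the Hamiltonian field of \eqref{eq:trace}, for $t$ near $t_0$.

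Both $f$ and the symplectic form are invariant under translation in $t$. So near any point $(N,t)$, the function $f$ is annihilated by the Hamiltonian fields of an interval of translates of \eqref{eq:trace}. It is therefore annihilated by the fields of $\ell_a$ and of $t-t_a$. It is also annihilated by the field of $\theta$. Consequently $f$ is almost everywhere constant near $N$, provided that the differentials $d\ell_a$ span the cotangent space at $N$ of the level set of $\theta$.

We claim that this holds when $\theta=\pi$. Then $N$ is an orbifold, so every simple arc from $p_1$ to $p_2$ is isotopic to a simple geodesic arc. Let $w$ be a vector tangent to $\{\theta=\pi\}$ and killed by all the $d\ell_a$. Let $\delta$ be an essential, non-peripheral simple closed curve in $N-\{p_1,p_2\}$. If $\delta$ bounds a neighborhood of an arc $a$, then $\ell_\delta=2\ell_a$ and $d\ell_\delta(w)=0$. Otherwise, choose $a$ crossing $\delta$ essentially, and let $a_n$ be its image under $n$ Dehn twists about $\delta$. Then
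\[
\cosh\ell_{a_n}=\sum_j A_je^{jn\ell_\delta/2},
\]
a finite sum with smooth coefficients independent of $n$. Some $A_j$ with $j>0$ is non-zero, since $\ell_{a_n}\to\infty$. Differentiating along $w$ and comparing the terms $ne^{jn\ell_\delta/2}$ gives $d\ell_\delta(w)=0$ again. The traces of simple closed curves generate the $\mathrm{SL}_2$ character ring of a punctured surface \cite{gx}, so $w=0$. This proves the claim.

The locus $\{\theta=\pi\}$ is connected, so $f$ equals a constant $f_0$ almost everywhere on a neighborhood of it. Finally, for an arbitrary connected $N$, let $a$ be a shortest arc from $p_1$ to $p_2$. For an open set of pairs near $(N,t_0)$, the second node constructed above lies over that neighborhood. Hence $f=f_0$ almost everywhere near $N$.
\end{proof}

\section{Incomplete leaves}

\begin{proof}[Proof of Proposition \ref{prop:incomplete}]
Let $Y_t$, $t<T$, be a unit speed geodesic of the leaf that cannot be extended, and let $y_T=\lim y_t$. Write $r=T-t$, and let $G_t\subset\pi_1$ be generated by the elements of length at most $2r$ in $Y_t$. This is the image of the fundamental group of the closed ball $B_r$ about $b$, so it is the group of a subsurface. It is non-trivial, as otherwise we could extend the geodesic. Since lengths are $2$-Lipschitz, $G_t$ decreases with $t$. It is therefore equal to a fixed group $G$ for $t$ near $T$.

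Let $L(\varrho)$ be the length of $\partial B_\varrho$. The Fiala--Hartman inequality \cite{har} gives
\[
L(\varrho)-L(r)\le\int_r^\varrho\big(2\pi\chi(B_v)+2\pi+\operatorname{Area}B_v\big)\,dv .
\]
Also $L(r)=O(r)$ and $\operatorname{Area}B_v=O(v^2)$. If $G$ had rank at least three, then $\chi(B_v)\le-2$ for $v\ge r$, and $L$ would become negative at a radius $O(r)$. If $G$ has rank two, then it has a basis of loops of length at most $2r$. Their holonomies approach the stabilizer of $y_T$, so the trace of their commutator tends to $2$. This trace does not depend on the basis, so it equals $2$. Then $\rho(G)$ is solvable, contrary to (G1).

Thus $G=\langle\gamma\rangle$, where $\gamma$ is the shortest loop, and $\rho(\gamma)$ is an irrational rotation about $y_T$. The cone points within distance $2r$ of $\tilde b$ develop into the circle of radius $r$ about $y_T$. The triangle with vertices $y_t$, $\rho(\gamma)y_t$, $y_T$ meets this circle only at two of its vertices, so it lifts to the universal cover along the loop $\gamma$. Its other two sides project to twins with a common endpoint. Any further intersection or self-intersection of these twins would give a non-trivial power of $\rho(\gamma)$ carrying a point of $[y_t,y_T)$ into $[y_t,y_T)$, which is impossible. So they form a node.
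\end{proof}

\section{Complete leaves: limits with a short loop}\label{sec:complete}

In this section and the next we fix a complete leaf satisfying (G1) and (G2), and we identify it with $\HH$. The goal of this section is Proposition \ref{prop:thin}, which describes the surfaces of the leaf on which $s$ is small.

\subsection{Two consequences of completeness}

\begin{lemma}\label{lem:riccati}
Every loop satisfies $|\nabla d_\gamma|\le d_\gamma$. Consequently $\log|\gamma|$ is $1$-Lipschitz on the leaf for every $\gamma\ne1$.
\end{lemma}

\begin{proof}
Set $\kappa_\gamma=|\nabla d_\gamma|/d_\gamma$, and let $\kappa(y)$ be the maximum of $1$ and the numbers $\kappa_\gamma(y)$, over all loops at $y$. Only loops of length at most $2$ matter, and locally there are finitely many of these.

The function $\kappa$ is upper semicontinuous. Indeed, suppose that a loop $\gamma$ breaks into loops $\gamma_1,\dots,\gamma_k$ at a limit point $y$. Then $d_\gamma\le\sum d_{\gamma_i}$, with equality at $y$. So $\nabla d_\gamma=\sum\nabla d_{\gamma_i}$ at $y$, and $\kappa_{\gamma_i}\ge\kappa_\gamma$ there for some $i$.

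Suppose that $\kappa(y_0)>1$. Let $y$ minimize $\operatorname{arcoth}\kappa+\frac12d(\cdot,y_0)$, and let $\gamma$ realize $\kappa(y)>1$. By \eqref{eq:disp}, $\rho(\gamma)$ is elliptic and $\partial_r^2d_\gamma\le2\tanh(d_\gamma/2)\le d_\gamma$. As we move towards its fixed point at unit speed, we therefore have $\dot\kappa_\gamma\ge\kappa_\gamma^2-1$. So $\operatorname{arcoth}\kappa_\gamma$ decreases at rate at least one, contradicting the choice of $y$.

The last statement follows by decomposing $\gamma$ into loops.
\end{proof}

\begin{lemma}\label{lem:hyp}
Both members of every minimal pair are hyperbolic.
\end{lemma}

\begin{proof}
By (G1) and (G2) we need only exclude elliptics. Consider the pairs $(y,\gamma)$ for which $\gamma$ is elliptic and belongs to a minimal pair at $y$. If there are any, choose one minimizing $r+\frac12d(y,y_0)$, where $y_0$ is fixed and $r>0$ is the distance from $y$ to the fixed point of $\rho(\gamma)$.

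Move $y$ towards this fixed point. By \eqref{eq:disp}, $\log\sinh(d_\gamma/2)$ decreases at rate $\coth r$. For every other member of a minimal pair at $y$, the rate is strictly smaller, unless it has the same fixed point. So $\gamma$ stays in a minimal pair for a short time, and we contradict the choice of $(y,\gamma)$.
\end{proof}

Suppose now that $s$ is small. By \eqref{eq:grad} and Lemma \ref{lem:riccati}, the shortest loop $\beta$ has a \emph{small side}, where the angle at $b$ is $\pi+O(s)$, and a \emph{big side}, where it is $3\pi+O(s)$. In a frame at $y$, its holonomy is $O(s)$-close to the identity.

We call $\beta$ \emph{inner} if the small angle is at most $\pi$, and \emph{outer} otherwise. The type changes exactly when $y$ crosses the axis of $\rho(\beta)$. The small sector develops towards the axis if $\beta$ is inner, and away from it if $\beta$ is outer.

If $s\ll c$, the small side begins with a long thin annulus isometric to part of $\HH/\langle\rho(\beta)\rangle$. This annulus cannot run into $b$ while its circumference is much less than $c$. If $\beta$ is inner, the annulus narrows down to a closed geodesic. If $\beta$ is outer, it widens, and we call it the \emph{funnel} of $\beta$.

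\subsection{The limit of the big side}
Call a sequence $y_n$ \emph{degenerating} if $s(y_n)\to0$ and $c(y_n)$ is bounded below. Cut along $\beta_n$, and let $W_n$ be the component containing the big side, based at the big corner.

In the universal cover, the only cone points closer than $c$ to $\tilde b$ are the $\beta_n^k\tilde b$. Hence the rays on the big side that make an angle at least $\pi/2$ with both ends of $\beta_n$ minimize the distance to $b$ up to length $c/2$. So a ball of fixed small radius in $W_n$ is a sector of angle $2\pi+O(s)$, whose sides are joined by a strip of width $O(s)$. A subsequence of $W_n$ therefore converges to a \emph{smooth}, complete hyperbolic surface $Z$ of finite area.

Conjugate so that $y_n=y$ is constant. Then $Z=\HH/\Gamma$, where $\Gamma$ consists of the limits of the holonomies of elements of bounded length. Moreover $\rho(\beta_n)=\exp(s_nX_n)$, where $s_n=s(y_n)$, and we may assume that $X_n$ converges to a non-elliptic Killing field $X$ with $|X(y)|=1$. If we move $y$ to any fixed $y'\in\HH$, then by Lemma \ref{lem:riccati} all lengths change by bounded factors. The new sequence is again degenerating, and its limit is the same surface $Z$, based at the image of $y'$. The length $s_n$ is multiplied by $|X(y')|+o(1)$. We call this a \emph{bounded move}.

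\begin{lemma}\label{lem:nocusp}
The limit $Z$ of a degenerating sequence is compact.
\end{lemma}

\begin{proof}
Suppose that $Z$ has a cusp. We may assume that all the $\beta_n$ have the same type. The fixed points in $\partial\HH$ belonging to the cusp are dense. So we can choose one, $\xi$, that is not a zero of $X$, and such that bounded moves to points near $\xi$ preserve the type. All bounded moves below are chosen in this way. Note that $|X|\to\infty$ at $\xi$.

The cusp is a limit of thin annuli in $W_n$. Follow such an annulus in the direction in which it narrows. Either we reach a closed geodesic $\delta_n$, of length $\lambda_n\to0$, or we run into $b$. In the second case $\beta_n$ is outer and the annulus is its funnel.

\smallskip
\emph{Step 1: if there is a geodesic $\delta_n$, we may assume $s_n\ge\sqrt{\lambda_n}$.}
Let $A_n$ be the set of points of the leaf at which the following hold:
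\begin{itemize}
\item $s\le\sqrt{\lambda_n}$ and $c\ge1/2$;
\item the shortest loop has the given type;
\item $\delta_n$ is still a geodesic of length $\lambda_n$, at distance at most $\log(1/\lambda_n)+2$ from the big corner in the cut surface.
\end{itemize}
A bounded move to the horocycle of length one about the cusp achieves everything except possibly the bound on $s$. So either we are done or $A_n\ne\varnothing$. In the latter case, choose a point of $A_n$ at which $s$ is at least half of its supremum over $A_n$. These points form a degenerating sequence whose limit has a cusp coming from $\delta_n$. Make a bounded move to a lift of the horocycle of length one, far enough out that $s$ is multiplied by more than $3$. The new points are not in $A_n$, so they satisfy $\sqrt{\lambda_n}<s\le C\sqrt{\lambda_n}$.

\smallskip
\emph{Step 2: normalization.}
Make a long bounded move towards $\xi$, and use the upper half plane with $\xi=\infty$ and $y=i$. The cusp group is generated by $z\mapsto z+c_1$, with $c_1$ as small as we like. After orienting $\beta_n$, the field $X$ is as close as we like to $-z^2\partial_z$. So the ends of $\beta_n$ are nearly horizontal, and its small sector points down if $\beta_n$ is inner and up if it is outer.

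\smallskip
\emph{Step 3: the inner case.}
Let $(\beta_n,\gamma_n)$ be a minimal pair, with $\rho(\gamma_n)$ tending to $z\mapsto z+c_1$. Measure angles at $b$ so that the small sector of $\beta_n$ is approximately $[0,\pi]$. The ends of $\gamma_n$ lie on the big side and are nearly horizontal. They make angles at least $\pi/4$ with the ends of $\beta_n$, since otherwise the third side of the triangle spanned by the two loops would be shorter than $\gamma_n$. So they lie near $2\pi$ and $3\pi$.

The loops $\beta_n$ and $\gamma_n$ therefore span a pair of pants whose third boundary curve is the nearly straight concatenation $\beta_n\gamma_n$. The side of $\gamma_n$ facing away from this pair of pants is the sector $[2\pi,3\pi]$, which points down. Hence the third boundary curve faces up the cusp, and $\beta_n\gamma_n$ is freely homotopic to $\delta_n$.

Lift $\rho(\beta_n\gamma_n)$ to matrices $D_n\to\left(\begin{smallmatrix}1&c_1\\0&1\end{smallmatrix}\right)$. Then $\tr D_n=2+O(\lambda_n^2)=2+o(s_n)$ by Step 1. As a matrix, $X$ is close to $\left(\begin{smallmatrix}0&0\\1&0\end{smallmatrix}\right)$, so
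\[
\tr\rho(\gamma_n)=\tr\big(e^{-s_nX_n}D_n\big)=2-s_nc_1X_{21}+o(s_n)<2 .
\]
Thus $\gamma_n$ is elliptic, contradicting Lemma \ref{lem:hyp}.

\smallskip
\emph{Step 4: the outer case.}
Move $y$ upwards, in the direction for which the twin on the big side runs radially up the thin annulus of the cusp. The other twin runs monotonically out along the funnel of $\beta_n$.

Suppose first that these two annuli coincide. The twins then run towards each other, and they are disjoint until they reach the same level. Stop when their tips are at distance $1/10$; the circumference there tends to zero. After the move, the shortest segment between the tips is a loop of length $1/10$ whose two ends both develop nearly upwards. By \eqref{eq:grad}, this contradicts Lemma \ref{lem:riccati}.

Otherwise the cusp contains a geodesic $\delta_n$, and the twins lie in disjoint annuli. Stop when the circumference of the funnel reaches $c_1/10$. This takes time $\log(1/s_n)+O(1)$. The circumference at the other tip is then comparable to $s_n\gg\lambda_n$, so that tip has not reached $\delta_n$. Near the new branch point, the surface consists of the two annuli glued along the slits. Its shortest loop goes around the collar of $\delta_n$, is inner, and has length tending to zero, while $c$ is bounded below. The loop around the funnel lies on the big side. Its length is bounded above and below and its translation length tends to zero, so its limit is parabolic. We have produced a degenerating sequence of inner type whose limit has a cusp, and this was excluded in Steps 1--3.
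\end{proof}

It follows that there is $c_*>0$ such that
\begin{equation}\label{eq:sys}
\text{every limit $Z$ of a degenerating sequence has systole at least }2c_* .
\end{equation}
Indeed, given limits with systoles tending to zero, use bounded moves to put their base points in the thick part. A diagonal sequence then contradicts Lemma \ref{lem:nocusp}.

\subsection{Two short loops}
We will use the following observation. If $s$ is small and $c>3s$, then $\beta$ remains the shortest loop as $y$ moves straight to its axis. Indeed, by \eqref{eq:disp} the length of $\beta$ after time $t$ is at most $(2+o(1))se^{-t}$, while by Lemma \ref{lem:riccati} the elements outside $\langle\beta\rangle$ have length at least $ce^{-t}$.

\begin{lemma}\label{lem:pants}
If $c(y)$ is sufficiently small, then all minimal pairs at $y$ span the same pair of pants and generate the same subgroup of $\pi_1$.
\end{lemma}

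\begin{proof}
Take a sequence with $c\to0$, and rescale so that $c=1$.

If $s/c$ is bounded below, a subsequence converges to a complete, non-compact flat surface with one cone point of angle $4\pi$. By the Cohn-Vossen inequality its Euler characteristic is at least $-1$, with equality only if all its ends are cylinders. Equality holds because it contains a minimal pair. Its linear holonomy is trivial by Lemma \ref{lem:riccati}. If it were a punctured torus, the core of its cylinder would be a commutator of translations and would have length zero. So it is a pair of pants, and the lemma holds along the subsequence.

If $s/c\to0$, the big sides converge, as in the previous subsection, to a smooth complete flat surface with a non-trivial loop. If this is a cylinder, then all minimal pairs lie in the cylinder minus the hole bounded by $\beta$, which is a pair of pants. If it is a torus, then $\beta$ bounds a one-holed torus on its big side. Move $y$ to the axis of $\beta$. The one-holed torus then has geodesic boundary with one corner of angle $3\pi$. By Gauss--Bonnet its area is zero, which is absurd.
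\end{proof}

\begin{proposition}\label{prop:thin}
There is $s_0>0$ such that, whenever $s(y)\le s_0$, we have $c(y)\ge c_*$ and the shortest loop separates. Its big side has uniformly bounded diameter and contains no essential, non-peripheral closed curve shorter than $c_*$.
\end{proposition}

\begin{proof}
Fix $\varepsilon<\min(c_*,1/10)$ small enough for Lemma \ref{lem:pants}. By \eqref{eq:sys} there is $s_0$ such that $c\ne\varepsilon$ on $\{s\le s_0\}$. We claim that $c>\varepsilon$ on this set. Granting the claim, every sequence with $s\to0$ is degenerating, and the proposition follows from Lemma \ref{lem:nocusp} and \eqref{eq:sys} after decreasing $s_0$.

Suppose that $c<\varepsilon$ on a component $\Omega$ of $\{s\le s_0\}$. By Lemma \ref{lem:pants}, all minimal pairs over $\Omega$ are bases of the group of one pair of pants. The shortest loops are boundary curves of this pair of pants, so they have at most three different translation lengths. In particular $\ell:=\inf_\Omega s>0$.

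A loop of length less than $2\ell$ cannot break while $y$ stays in $\Omega$. So from any point of $\Omega$ with $s<2\ell$ we can move within $\Omega$ to the axis of the shortest loop, and then along that axis. Since there are only finitely many translation lengths, we find a loop $\beta$ with translation length exactly $\ell$. Along the whole axis $y_t$, parametrized by arc length, $\beta$ is a closed geodesic and a shortest loop.

Let $(\beta,\gamma_t)$ be a minimal pair at $y_t$. As in Step 3 above, the ends of $\gamma_t$ make angles at least $\pi/4$ with those of $\beta$. They lie on the same side of $\beta$ and are about $\pi$ or $3\pi$ apart, so they lie on the big side. We claim that at $y_t$
\begin{equation}\label{eq:powers}
|\beta^j\gamma_t\beta^k|\ge(|j|+|k|-2)\,\ell .
\end{equation}
Let $A$ be the lift of $\beta$ through $\tilde b$. The geodesic from $\beta^{-j}\tilde b$ to $\gamma_t\beta^k\tilde b$ follows $A$, crosses to $\gamma_tA$, and then follows $\gamma_tA$. The crossing segment, the lift of $\gamma_t$, and two subsegments of these lines bound a geodesic quadrilateral or two triangles, possibly degenerate. By Gauss--Bonnet, a side of such a polygon cannot pass through a point with interior angle $3\pi$. So each subsegment has length at most $\ell$, which gives \eqref{eq:powers}.

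Since $(\beta,\gamma_t)$ and $(\beta,\gamma_{t+1})$ are bases of the same free group, $\gamma_t^{\pm1}=\beta^j\gamma_{t+1}\beta^k$ for some $j,k$. At $y_{t+1}$ we have $|\gamma_t|\le e\varepsilon$ by Lemma \ref{lem:riccati}, so \eqref{eq:powers} gives $(|j|+|k|)\ell\le5\varepsilon$. Summing, we obtain $d_{\gamma_0}(y_T)\le\varepsilon+5\varepsilon T$ for positive integers $T$. But by (G1), $\rho(\gamma_0)$ does not fix an endpoint of the axis of $\rho(\beta)$, so $d_{\gamma_0}(y_T)\ge2T-C$. This contradiction proves that $c>\varepsilon$ on $\{s\le s_0\}$.
\end{proof}

\section{A minimum principle for capacity}\label{sec:cap}

Let $W$ be a compact hyperbolic surface of positive genus with one branch point $b$ and one boundary curve, which is a geodesic or a circle. Choose a connected double cover of $W$. The cover has two boundary curves. Let $u$ be the harmonic function on it with boundary values $+1$ and $-1$, and let $\Capa(W)$ be its Dirichlet integral. Note that $u$ is odd under the deck involution. We regard the cover as part of the data, and we allow the limiting case $b\in\partial W$.

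\begin{lemma}\label{lem:min}
Let $\mathcal K$ be a compact family of such surfaces that is invariant under small moves of $b$ whenever $b\notin\partial W$. Then the minimum of $\Capa$ on $\mathcal K$ is attained at a surface with $b\in\partial W$.
\end{lemma}

\begin{proof}
Suppose that $b$ is interior. Near $b$, write the developing map as $w=y+\zeta^2$ and write $\partial u=(h+O(\zeta))\,d\zeta$. Both $\Capa$ and $h$ are real analytic functions of $y$. The first variation of the Dirichlet integral is the pairing of the Hopf differential $(\partial u)^2$ with the variation of the conformal structure. For the motion of a branch point this pairing is a residue \cite{ra}:
\begin{equation}\label{eq:rauch}
\frac{\partial \Capa}{\partial y}=C\operatorname{Res}_{\zeta=0}\frac{(\partial u)^2}{dw}=\frac C2\,h^2,\qquad C\neq0.
\end{equation}
The two lifts of $b$ contribute equally, since $u$ is odd.

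We claim that $\Capa$ is constant near any local minimum $y$. Otherwise the set of nearby minima is an analytic set of dimension at most one. If $y$ is isolated in it, then by analyticity $y$ is an isolated zero of the gradient, and it has index one. But \eqref{eq:rauch} shows that the index is even. If the set contains an arc, then near a general point of the arc $\Capa-\min$ is a non-vanishing multiple of an even power of a defining function. The gradient then vanishes to odd order along a transversal, while by \eqref{eq:rauch} the order is even. This proves the claim.

Among the minimizers in $\mathcal K$, choose one for which the distance from $b$ to $\partial W$ is least. If this distance is positive, move $b$ slightly along a shortest path to $\partial W$. By the claim we obtain another minimizer, and the distance has decreased. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:complete}]
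Suppose that the leaf is complete. We will use the fact that the length of a closed geodesic is locally constant along the leaf as long as the geodesic avoids $b$.

\smallskip
\emph{Case 1: $\inf s>0$.} Then the systole is bounded below on the leaf, so the closure of the leaf in $\M$ is compact. Fix a small $\varrho>0$. Let $\mathcal K$ consist of the surfaces $Y-D$, with all their double covers, where $Y$ is in this closure and $D$ is an open round disc of radius $\varrho$ not containing $b$. By compactness,
\[
\Capa=\frac{4\pi}{\log(1/\sigma)+O(1)},
\]
where $\sigma$ is the diameter of $D$ in the smooth hyperbolic metric conformal to $Y$. When $D$ is far from $b$ we have $\sigma\asymp\varrho$. When $b\in\partial D$ we have $\sigma\asymp\sqrt\varrho$, and the capacity is about twice as large. This contradicts Lemma \ref{lem:min}.

\smallskip
\emph{Case 2: $\inf s=0$.} Consider the shortest loops at the points where $s\le s_0$. Let $m$ be the least genus of a big side that occurs for loops of arbitrarily small translation length. There is $\ell_*\in(0,s_0)$ such that all these loops with big side of genus less than $m$ have translation length at least $\ell_*$. Fix one such loop $\beta$ with big side of genus $m$ and with very small translation length $\ell$.

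By Proposition \ref{prop:thin}, $\beta$ is the shortest loop throughout the strip $\{d_\beta\le s_0\}$. Let $y_0$ be a point where $\beta$ is inner and has length $s_0$. Let $U$ be the component containing $y_0$ of the set where the closed geodesic homotopic to $\beta$ avoids $b$. For $y\in U$, let $W_y$ be the side of this geodesic that contains $b$. It has genus $m$.

No non-peripheral closed geodesic of $W_y$ is shorter than $\ell_*$. This is true at $y_0$ by Proposition \ref{prop:thin}. If it failed elsewhere in $U$, then at some point a geodesic shorter than $\ell_*$ would pass through $b$, and so would be a power of the shortest loop. The big side of that loop cannot contain the short curve $\beta$, by Proposition \ref{prop:thin}. So it lies in $W_y$ and has genus less than $m$, contrary to the choice of $\ell_*$. Hence the closure $\mathcal K$ of the family $W_y$, $y\in U$, with all double covers, satisfies the hypotheses of Lemma \ref{lem:min}.

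In the following estimates the constants do not depend on $\ell$. At $y_0$ the boundary has a collar of modulus at least $1/(C\ell)$, so
\[
\Capa(W_{y_0})\le C\ell .
\]
Now let $W\in\mathcal K$ have $b\in\partial W$. Then $W$ is a limit of big sides as in Proposition \ref{prop:thin}. It contains the embedded sector of angle $3\pi$ and radius $\ell/4$ at $b$, on whose sides $u=1$ in one sheet of the cover. It also contains an embedded sector at $b$ of angle $2\pi$ and radius $c_*/4$. Away from $b$ its geometry is uniformly bounded. Since $u$ is odd, the Poincar\'e inequality and interior estimates give $|u|^2\le C\Capa(W)$ at distance $c_*/8$ from $b$. So either $\Capa(W)\ge1/C$, or $u$ falls from $1$ to below $1/2$ across these sectors. In both cases the length--area inequ
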